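\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,longtable}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Cbb}{{\mathbb C}}
\newcommand{\Zbb}{{\mathbb Z}}
\newcommand{\Pbb}{{\mathbb P}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title{Smooth projective spherical varieties with Picard number~1}
\author{Claude}
\date{Autonomous unpublished manuscript}
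\maketitle

\begin{abstract}
We classify all smooth projective spherical varieties with Picard number~1. Besides the flag varieties and Pasquier's horospherical varieties there are exactly 21 of them, the largest of dimension 41.
\end{abstract}

\section*{Introduction}

A normal complex variety with an action of a connected reductive group is spherical if a Borel subgroup has a dense orbit. It is horospherical if moreover the stabilizer of a general point contains a maximal unipotent subgroup.

B.~Pasquier classified the smooth projective horospherical varieties with Picard number~1 \cite{Pa07,Pa09}. The non-homogeneous ones have rank~1 and two orbits under their automorphism group. They are indexed by the triples
$$(B_m,\omega_{m-1},\omega_m)_{m\geq3},\quad (B_3,\omega_1,\omega_3),\quad (C_m,\omega_{k-1},\omega_k)_{2\leq k\leq m},\quad (F_4,\omega_2,\omega_3),\quad (G_2,\omega_2,\omega_1).$$
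The third series consists of the odd symplectic grassmannians $IG(k,2m+1)$. In \cite{Pa09} he proposed to study the other spherical varieties with Picard number~1. We classify them, with no assumption on the group, the rank or the spherical roots.

\begin{teo}\label{main}
The smooth projective spherical varieties with Picard number~1 are, up to isomorphism:
\begin{description}
\item[(i)] the flag varieties with Picard number~1;
\item[(ii)] the non-homogeneous horospherical varieties listed above;
\item[(iii)] the varieties $X_1,\dots,X_{21}$ of Table~1.
\end{description}
The three classes are disjoint and the $X_i$ are pairwise non-isomorphic.
\end{teo}

Several $X_i$ are known. The two-orbit varieties $X_1,X_2$ come from \cite{Pa09}, and $X_4,\dots,X_9$ come from A.~Ruzzi's classification in the symmetric case \cite{Ru}. The varieties $X_{14},X_{15}$ have the invariants of linear sections of codimension~2 of the Cayley plane and of $Gr(2,6)$; see \cite{BFM} for such sections. The varieties $X_3,X_{17},X_{18},X_{10},X_{19}$ have the invariants of zero loci of spinor bundles on $OG(3,n)$, $9\leq n\leq12$, and on $OG(4,12)$; compare the recent preprint of A.~Frassineti and L.~Manivel \cite{FM}. We do not use these models and claim no priority for individual examples. Our contribution is the complete list.

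Flag varieties carry a great many spherical actions \cite{AP}, and the proof avoids listing them. It starts from a curve on which the tangent bundle is not nef, and reconstructs the variety from that curve. The use of Borel-stable curves goes back to M.~Brion \cite{Br93}. Smoothness is tested by comparison with spherical modules, as in \cite{Ga}.\\

The plan is the following. Section~\ref{s1} attaches a diagram to each variety and lists the diagrams of spherical modules.

Section~\ref{s2} finds all diagrams for which the tangent bundle is not nef.

Section~\ref{s3} shows that a spherical variety with nef tangent bundle is homogeneous.

Section~\ref{s4} constructs the $X_i$, identifies the other diagrams of Section~\ref{s2}, and proves Theorem~\ref{main}.

Section~\ref{s5} gives two consequences for two-orbit varieties.

\section{Notation}\label{s1}

Let $G$ be a connected reductive group over $\Cbb$ with simply connected derived group $G'$. Fix a maximal torus $T$ and opposite Borel subgroups $B,B^-$ containing it. Simple roots are called \emph{nodes} and are numbered as in Bourbaki. Let $X$ be a smooth projective spherical $G$-variety of rank $r$, whose Picard group is generated by the ample bundle $\Oc(1)$. We assume that no simple factor of $G$ acts trivially. For the general theory we refer to \cite{Lu,Ti}.

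\subsection{Diagrams}

Let $\Delta$ be the set of $B$-stable prime divisors. Each $K\in\Delta$ is the divisor of a $B$-eigensection $f_K$ of some $\Oc(d(K))$, of weight $\lambda_K$. We call $d(K)\geq1$ its \emph{degree}. The weight lattice $M$ of $X$ is the kernel of $d:\Zbb\Delta\to\Zbb$, so $\sharp\Delta=r+1$. We write $c(K,m)$ for the coefficient of $K$ in $m\in M$, and say accordingly that $K$ is positive or negative in $m$.

A node $\alpha$ \emph{moves} $K$ if $\langle\lambda_K,\check\alpha\rangle>0$. We then say that $K$ is a color of $\alpha$ and that $\alpha$ is a node of $K$. A node is \emph{white} if it moves some divisor, and \emph{black} otherwise.

Let $\Sigma\subset M$ be the set of spherical roots, simply called \emph{roots} below. They are linearly independent, their mutual scalar products are $\leq0$, and $G$-invariant valuations are $\leq0$ on them. We denote by $[\sigma]$ the set of colors of the nodes in the support of $\sigma$. There are four kinds of roots.
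\begin{itemize}
\item \emph{Edges.} The root is a node $\alpha$. It moves two colors $K,K'$ and its positive part is $K+K'$. Such colors are called \emph{split}, and $K,K'$ are \emph{partners}.
\item \emph{Roots of type $A$.} The root is $\alpha_1+\dots+\alpha_n$ in $A_n$, $n\geq2$. Only the two ends are white, and the positive part is the sum of their colors.
\item \emph{Loops.} Here $[\sigma]$ is a single color $K$, called \emph{looped}. The positive part is $2K$ for $2\alpha$, for $\alpha+\alpha'$ with $\alpha\perp\alpha'$, and for
$$2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n\ (D_n,\ n\geq3),\qquad 2\alpha_1+\dots+2\alpha_n\ (B_n,\ n\geq2),$$
$$4\alpha_1+2\alpha_2\ (G_2),\qquad \alpha_1+2\alpha_2+3\alpha_3\ (B_3),$$
whose white nodes are $\alpha_1,\alpha_1,\alpha_1,\alpha_3$. The last one is the \emph{spin loop}. The positive part is $K$ for $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ ($C_n$, $n\geq3$, white node $\alpha_2$) and for $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ ($F_4$, white node $\alpha_4$).
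\item \emph{Mixed roots.} There are two white nodes, the \emph{head} and the \emph{foot}, and the positive part is the color of the head. The root is the above root of $C_n$ (head $\alpha_2$, foot $\alpha_1$), or $\alpha_1+\dots+\alpha_n$ in $B_n$, $n\geq2$ (head $\alpha_1$, foot $\alpha_n$), or $\alpha_1+\alpha_2$ in $G_2$ (head $\alpha_2$, foot $\alpha_1$).
\end{itemize}
Roots are primitive in $M$, except that we double those which are half of a loop other than $2\alpha$. A white node that is not an edge moves exactly one color. A color that is neither split nor looped is \emph{plain}; it has one node. Put $\varepsilon_\alpha=2$ if $2\alpha\in\Sigma$, and $\varepsilon_\alpha=1$ otherwise. Then
\begin{equation}\tag{L}
\langle m,\check\alpha\rangle=\varepsilon_\alpha\sum_{\alpha\text{ moves }K}c(K,m)\qquad(m\in M).
\end{equation}

A node is \emph{adjacent to} $\sigma$ if it lies outside the support of $\sigma$ and has a neighbor in it. By (L), such a node is white and has a color negative in $\sigma$. Conversely, let $K\notin[\sigma]$ be negative in $\sigma$. Then each node of $K$ is adjacent to $\sigma$, unless it is an edge joining $K$ to a color positive in $\sigma$. We use these two remarks constantly. We also use that a connected Dynkin diagram is a tree with at most one branch node or multiple bond.

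The \emph{diagram} of $X$ consists of $G'$, the set $\Delta$ with its degrees and $G'$-weights, and $\Sigma\subset\Zbb\Delta$. It determines $X$. Indeed the torus with character group $M/(M\cap\mathbb Q\Sigma)$ acts on $X$ by $G$-automorphisms and may replace the connected center of $G$. The diagram then gives the Luna datum, which determines the open orbit \cite{Lo1}, and it gives the colored fan.

For $F\subset\Delta$ put $\Sigma_F=\{\sigma\in\Sigma\mid[\sigma]\subset F\}$. By the local structure theorem, the complement of the divisors outside $F$ is $P^u\times Z_F$. Here $P=LP^u$ is the stabilizer of this open set and $Z_F$ is a smooth affine spherical $L$-variety. Its Borel-stable prime divisors are indexed by $F$, and its roots are those of $\Sigma_F$ with the same coefficients on $F$ \cite{Lo2,Ga}. We say that $F$ \emph{is a module} if these data are those of a spherical module.

A \emph{sink} of $F$ is an element that is positive in no root of $\Sigma_F$. We call $F$ \emph{conical} if no non-empty sum of roots of $\Sigma_F$ has all its coefficients on $F$ non-negative. This holds as soon as some positive function on $F$ is $\leq0$ on $\Sigma_F$.

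\subsection{Spherical modules}

Spherical modules were classified by Kac, Benson--Ratcliff and Leahy. Their weights and roots are tabulated in \cite[\S5]{Kn98}; see also \cite{Ga}. A spherical $L$-module is a direct sum of \emph{blocks}, on which disjoint sets of simple factors of $L$ act.

The divisors of a block are called its \emph{vertices}. A vertex $E$ is \emph{primitive} if its equation is linear; it then corresponds to a simple summand $V_E$. Let $\deg_E(K)$ be the degree of the equation of $K$ in the variables of $V_E$, and put $e=\sum_E\deg_E$. These functions vanish on the roots of the module, which determines them. A vertex moved by no node of $L$ is an \emph{invariant}. The blocks are as follows, with $E_0=0$.

\begin{description}
\item[(J)] Vertices $E_1,\dots,E_p$, with $E_1$ primitive, and loops $\tau_i=2E_i-E_{i-1}-E_{i+1}$ for $i<p$. The modules are:
\begin{itemize}
\item $\Cbb^p\otimes\Cbb^q$ with $1\leq p\leq q$, where $\tau_i=\beta_i+\beta'_i$;
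\item $S^2\Cbb^p$, where $\tau_i=2\beta_i$;
\item $\Lambda^2\Cbb^q$, where $p=\lfloor q/2\rfloor$ and $\tau_i=\beta_{2i-1}+2\beta_{2i}+\beta_{2i+1}$;
\item $\Cbb^{2q}$ for $\Sp_{2q}$ ($p=1$), $\Cbb^{16}$ for $\Spin_{10}$ ($p=2$), and $\Cbb^{27}$ for $E_6$ ($p=3$);
\item $\Cbb^q,\Cbb^7,\Cbb^8$ for $\SO_q,G_2,\Spin_7$ ($p=2$).
\end{itemize}

\item[(P)] Vertices $E_1,\dots,E_N$. Put $u_k=E_k+E_{k+1}-E_{k-1}-E_{k+2}$.
\begin{itemize}
\item $\mathrm P_1(N)$, $N\geq3$: $\tau_k=u_k$ for $k\leq N-2$. The primitive vertices are $E_1,E_2$.
\item $\mathrm P_2(N)$, $N\geq6$ even: $\tau_k=u_k$ for $k\leq N-4$, $\tau_{N-3}=u_{N-3}-E_N$ and $\tau_{N-2}=u_{N-2}+E_N$. The primitive vertices are $E_2,E_{N-1}$.
\item $\mathrm P_3(N)$, $N\geq3$ odd: $\tau_k=u_k$ for $k\leq N-3$, and $\tau_*=E_{N-1}+E_N-E_{N-2}$. The primitive vertices are $E_2,E_N$.
\end{itemize}
The \emph{tensor} blocks are $\Cbb^p\otimes\Cbb^q\oplus\Cbb^q$ ($\mathrm P_1$) and $\Cbb^p\otimes\Cbb^q\oplus\Cbb^{q*}$ with $q\geq3$ ($\mathrm P_2$ if $p\geq q$, $\mathrm P_3$ if $p<q$). The $\tau_k$ are edges lying alternately in the two simple factors, and $\tau_k$ is adjacent to $\tau_{k+2}$. In $\mathrm P_3$ we have $\tau_{N-3}=\beta_{p-1}$ and $\tau_*=\beta_p+\dots+\beta_{q-1}$, and $\beta_p$ moves $E_{N-1}$.

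The \emph{exterior} blocks are $\Lambda^2\Cbb^N\oplus\Cbb^N$ ($\mathrm P_1$) and $\Lambda^2\Cbb^N\oplus\Cbb^{N*}$ with $N\geq5$ ($\mathrm P_2$, $\mathrm P_3$). Here $\tau_k=\beta_k+\beta_{k+1}$ and $\tau_*=\beta_{N-1}$. In all cases $V_{E_2}$ is the first summand.

\item[(T)] $\Cbb^p\otimes\Cbb^2\oplus\Cbb^2\otimes\Cbb^q$ with $p,q\geq2$. The primitive vertices are $A_1,A_2$, and the roots form a triangle of edges
$$\beta_0=A_1+A_2-A_3,\qquad\beta_1=A_1+A_3-A_2-H_1,\qquad\beta_2=A_2+A_3-A_1-H_2.$$
The same formulas, with roots of type $A_3$ and invariants $H_1,H_2$, describe the $\Spin_8$-module $\Cbb^8_+\oplus\Cbb^8_-$.

\item[(Caps)] In $\Cbb^2\otimes\Cbb^q$, in the tensor blocks $\mathrm P_1(3)$ and $\mathrm P_1(4)$, and on either side of (T), a sink $H$ is the second fundamental weight of a general linear factor. This factor may be replaced by a symplectic one of rank $\geq2$. This adds an invariant $H_0$ and a mixed root $H-H_0$, the \emph{cap}, whose foot is the first node. We keep the name of the block.

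\item[(Spin$_9$)] $\Cbb^{16}$, with the spin loop $2E_1-E_2$ and the mixed root $E_2-E_3$ of type $B_4$.

\item[(Sp)] $\Cbb^{2q}\otimes\Cbb^p$ for $\Sp_{2q}\times\SL_p$, with $p=3$, $q\geq2$ or with $p\geq4$, $q=2$. The primitive vertex is $C_2$. There are edges
$$\beta_1=C_1+C_2-C_3,\qquad \beta_2=C_3+C_4-C_2-C_5-H,$$
$$\beta'_1=C_2+C_3-C_1-C_4,\qquad \beta'_2=C_4+C_5-C_3.$$
If $q=2$ then $H=C_1$. Otherwise there is a mixed root $H-C_1$ with foot $\beta_2$. If $p\geq4$ there is also the edge $\beta'_3=C_1+C_3-C_2-C_4-H'$.
\end{description}

Three properties can be read from this list.
\begin{description}
\item[(B1)] A sink is negative in at most one root, with coefficient $-1$. No root has two negative sinks.
\item[(B2)] If $K$ is not primitive, then $\sum_E\deg_E(K)E-K$ is a non-empty sum of roots. If $K$ is plain and its node is an end of a component of type $A$, none of these roots contains that node.
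\item[(B3)] Removing a primitive vertex from a block leaves a conical set.
\end{description}

\section{Classification of the diagrams with non-nef tangent bundle}\label{s2}

\begin{teo}\label{classif}
If $T_X$ is not nef, then either $X$ is horospherical of rank~1, or its diagram appears in Table~1 or Table~2.
\end{teo}

In the tables, each heading names the elements of $\Delta$ and then gives $\Sigma$. The rows below it give the $G'$-weights in the same order. All degrees are 1, except for starred divisors, which have degree~2.

{\small
\begin{longtable}{lllcc}
\caption{The varieties $X_1,\dots,X_{21}$}\\
\hline
 & $G'$ & weights & dimension & index\\ \hline
\multicolumn{5}{l}{$(A,K)$:\quad $A-K$}\\
$X_1$&$F_4$&$\omega_3,\ \omega_1$&23&8\\ \hline
\multicolumn{5}{l}{$(A,K^*)$:\quad $2A-K$}\\
$X_2$&$G_2\times A_1$&$\omega_1+\omega',\ \omega_2$&8&6\\ \hline
\multicolumn{5}{l}{$(A,K)$:\quad $2A-2K$}\\
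$X_3$&$B_3$&$\omega_1+\omega_3,\ \omega_2$&10&4\\ \hline
\multicolumn{5}{l}{$(A,H^*,K)$:\quad $2A-H,\ \ 2H-3A-K$}\\
$X_4$&$G_2$&$2\omega_1,\ 2\omega_2,\ 0$&8&4\\
$X_5$&$G_2\times G_2$&$\omega_1+\omega'_1,\ \omega_2+\omega'_2,\ 0$&14&7\\ \hline
\multicolumn{5}{l}{$(A_1,A_2,K)$:\quad $2A_1-A_2-K,\ \ 2A_2-A_1-K$}\\
$X_6$&$A_2$&$2\omega_1,\ 2\omega_2,\ 0$&5&3\\
$X_7$&$A_2\times A_2$&$\omega_1+\omega'_1,\ \omega_2+\omega'_2,\ 0$&8&5\\
$X_8$&$A_5$&$\omega_2,\ \omega_4,\ 0$&14&9\\
$X_9$&$E_6$&$\omega_1,\ \omega_6,\ 0$&26&17\\
$X_{10}$&$A_5$&$\omega_1+\omega_4,\ \omega_2+\omega_5,\ \omega_3$&17&6\\
$X_{11}$&$E_6$&$\omega_1+\omega_5,\ \omega_3+\omega_6,\ \omega_4$&37&7\\
$X_{12}$&$E_6$&$\omega_3,\ \omega_5,\ \omega_2$&35&11\\ \hline
\multicolumn{5}{l}{$(A,H,K)$:\quad $A-H,\ \ 2H-A-K$}\\
$X_{13}$&$F_4$&$\omega_2,\ \omega_1+\omega_4,\ \omega_3$&26&6\\ \hline
\multicolumn{5}{l}{$(A_1,A_2,A_3,K)$:\quad $A_i+A_j-A_k-K$ for $\{i,j,k\}=\{1,2,3\}$}\\
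$X_{14}$&$D_4$&$\omega_1,\ \omega_3,\ \omega_4,\ 0$&14&10\\
$X_{15}$&$A_1^3$&$\omega+\omega',\ \omega+\omega'',\ \omega'+\omega'',\ 0$&6&4\\
$X_{16}$&$D_4$&$\omega_1+\omega_3,\ \omega_1+\omega_4,\ \omega_3+\omega_4,\ \omega_2$&15&5\\ \hline
\multicolumn{5}{l}{$(A,H,H',K,K')$:\quad $A+H-H'-K,\ \ A+H'-H-K',\ \ K+K'-A-H'$}\\
$X_{17}$&$B_3$&$\omega_1+\omega_3,\ \omega_1,\ \omega_3,\ \omega_2,\ \omega_2$&13&5\\ \hline
\multicolumn{5}{l}{$(A_1,\dots,A_5)$:\quad $A_i+A_{i+1}-A_{i-1}-A_{i+2}$ for $1\leq i\leq4$, indices mod 5}\\
$X_{18}$&$A_4$&$\omega_2,\ \omega_2+\omega_4,\ \omega_1+\omega_4,\ \omega_1+\omega_3,\ \omega_3$&14&5\\ \hline
\multicolumn{5}{l}{$(A_1,A_2,A_3,H_1,H_2,H_3)$:\quad $A_1+A_3-A_2-H_1,\ \ A_2+A_3-A_1-H_2,$}\\
\multicolumn{5}{l}{\qquad$A_1+A_2-A_3-H_3,\ \ H_3+H_1-H_2-A_1,\ \ H_3+H_2-H_1-A_2$}\\
$X_{19}$&$A_5$&$\omega_1+\omega_3,\ \omega_3+\omega_5,\ \omega_1+\omega_5,\ \omega_2,\ \omega_4,\ \omega_2+\omega_4$&20&6\\
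$X_{20}$&$E_6$&$\omega_3,\ \omega_5,\ \omega_2,\ \omega_1,\ \omega_6,\ \omega_1+\omega_6$&40&12\\
$X_{21}$&$E_6$&$\omega_1+\omega_2,\ \omega_2+\omega_6,\ \omega_1+\omega_6,\ \omega_3,\ \omega_5,\ \omega_4$&41&9\\ \hline
\end{longtable}

\begin{longtable}{llll}
\caption{Actions of smaller groups (the last column is justified in Section~\ref{s4})}\\
\hline
 & $G'$ & weights & variety\\ \hline
\multicolumn{4}{l}{$(A,A',K^*)$:\quad $A+A'-K$}\\
(a)&$G_2$&$\omega_1,\ \omega_1,\ \omega_2$&$X_2$\\ \hline
\multicolumn{4}{l}{$(A,A',H^*,K)$:\quad $A+A'-H,\ \ H-A-K$}\\
(b)&$G_2$&$\omega_1,\ \omega_1,\ \omega_2,\ 0$&$(B_3,\omega_1,\omega_3)$\\ \hline
\multicolumn{4}{l}{$(A,A',H,K)$:\quad $A+A'-H-K,\ \ H-A$}\\
(c)&$G_2$&$\omega_1,\ \omega_1,\ \omega_2,\ 0$&$(B_3,\omega_2,\omega_3)$\\ \hline
\multicolumn{4}{l}{$(A,C,C',K)$:\quad $A+C-C'-K,\ \ A+C'-C-K$}\\
(d)&$D_n$, $n\geq3$&$\omega_{n-1}+\omega_n,\ \omega_{n-1},\ \omega_n,\ \omega_{n-2}$&$(B_n,\omega_{n-1},\omega_n)$\\
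(e)&$A_3$&$\omega_2,\ \omega_1,\ \omega_3,\ 0$&$(B_3,\omega_1,\omega_3)$\\ \hline
\multicolumn{4}{l}{$(A,C,C',H,H',K)$:\quad $A+C-C'-H,\ \ A+C'-C-H',\ \ H-K,\ \ H'-K$}\\
\multicolumn{4}{l}{\qquad(put $H=K$ if $a=1$, and $H'=K$ if $b=1$; omit zero roots)}\\
(f)&$C_a\times C_b$&$\omega_1+\omega'_1,\ \omega_1,\ \omega'_1,\ \omega_2,\ \omega'_2,\ 0$&$IG(2,2a+2b+1)$\\ \hline
\multicolumn{4}{l}{$(A_1,\dots,A_4,K,H)$:\quad $A_1+A_2-A_3-H,\ \ A_2+A_3-A_1-A_4,\ \ A_3+A_4-A_2-K,$}\\
\multicolumn{4}{l}{\qquad$H-A_4$\quad($3\leq k\leq n+1$; if $k=n+1$ put $H=A_4$ and omit the last root)}\\
(g)&$C_n\times A_1$&$\omega_{k-1},\ \omega_{k-1}+\omega',\ \omega_{k-2}+\omega',\ \omega_{k-2},\ \omega_{k-3},\ \omega_k$&$IG(k,2n+3)$\\ \hline
\multicolumn{4}{l}{$(A_1,\dots,A_4,K)$:\quad $A_1+A_2-A_3-K,\ \ A_2+A_3-A_1-A_4,\ \ A_3+A_4-A_2-K$}\\
(h)&$A_4$&$\omega_1,\ \omega_2,\ \omega_3,\ \omega_4,\ 0$&$X_8$\\
(i)&$A_2\times A_1$&$\omega_1,\ \omega_1+\omega',\ \omega_2+\omega',\ \omega_2,\ 0$&$X_7$\\ \hline
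\end{longtable}}

\subsection{Consequences of smoothness}

An \emph{anchor} of a root $\sigma$ is a divisor $K\notin[\sigma]$ that is negative in $\sigma$ and is a sink of $[\sigma]\cup\{K\}$. The last condition always holds when $K$ is $G$-stable. When $K$ is split it means that $K$ has no partner in $[\sigma]$.

\begin{lem}\label{con}
Let $F$ be a proper subset of $\Delta$.
\begin{description}
\item[(a)] If $F$ is conical, it is a module. If moreover $F=\Delta\setminus\{K\}$, then $d(K)=1$.
\item[(b)] Some module $F^0\subset F$ contains all the sinks of $F$, together with every irreducible component of $\Sigma_F$ in which a sink is negative.
\item[(c)] Property (B1) holds for $F$.
\item[(d)] A split color $K$ is an anchor of at most one root, with coefficient $-1$. If $F$ is conical and contains neither $K$ nor a partner of $K$, then $K$ occurs in no root of $\Sigma_F$.
\end{description}
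\end{lem}

\begin{proof}
(a) Let $O$ be the closed $L$-orbit of $Z_F$, and suppose that the derived group $L'$ acts non-trivially on it. Then $\Cbb[O]$ contains a simple module of non-central highest weight $\chi$, and also its dual. Their product contains the constants, so $\chi+\chi^*$ lies in the cone spanned by $\Sigma_F$. It is also the weight of a regular function, which contradicts conicity.

So $L'$ fixes $O$. By Luna's slice theorem, $Z_F$ is the product of a torus and a spherical module, up to a finite central cover. If $F=\Delta\setminus\{K\}$ there are no non-constant units. Then $X\setminus K$ is an affine space, and its Picard group $\Zbb/d(K)$ is trivial.

(b) Let $\tau=\sum n_\sigma\sigma$ be a non-empty sum of roots of $\Sigma_F$ that is non-negative on $F$. By (L) it is dominant for $L$. If $n_\sigma=0$, then $(\tau,\sigma)\leq0$. So $\tau$ is orthogonal to the support of $\sigma$, it vanishes on $[\sigma]$, and it involves only roots orthogonal to $\sigma$.

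A sink that is negative in $\sigma$ forces $n_\sigma=0$, hence the same on the whole component of $\sigma$. So removing from $F$ the divisors positive in $\tau$ preserves the sinks and these components. Repeat until the set is conical.

(c) This follows from (b).

(d) Apply (c) to $[\sigma]\cup[\sigma']\cup\{K\}$, which misses the partners of $K$. For the second statement, $F\cup\{K\}$ is proper and conical, hence a module with invariant $K$. If $K$ occurred in a root, (B2) would show that $F$ is not conical.
\end{proof}

We call a set $F$ \emph{singular} if it violates (a), (b) or (c). \emph{A singular set is therefore equal to $\Delta$.} Each set called singular below either has a sink violating (b) or (c), or is conical and missing from the list of modules. Conicity is shown by the function $d$ or by the constant function 1, unless another function is given. Once $\Delta$ and $\Sigma$ are known, the degrees follow from $d(\Sigma)=0$ and Lemma~\ref{con}(a).

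\begin{lem}\label{edges}
Assume $r\geq3$.
\begin{description}
\item[(a)] Two edges with a common color are orthogonal. So if $KK'$ and $K'K''$ are edges, $K''$ has coefficient $-1$ in the first. Two disjoint edges joined by a third are adjacent nodes.
\item[(b)] The graph of edges has no cycle of length 4 and no longer chordless cycle.
\item[(c)] If three edges meet at a color, then either $\Delta$ is this star, or two of them lie in a triangle. In the second case the third is a long node, joined by a double bond to the opposite side of the triangle.
\end{description}
\end{lem}

\begin{proof}
(a) Otherwise each edge has coefficient $\leq-2$ on the remaining color of the other. A third edge on the three colors would close a cycle in the Dynkin diagram. So the three colors form a singular set, and $r=2$.

(b) A 4-cycle $\gamma_1,\dots,\gamma_4$ gives $\check\gamma_1+\check\gamma_3=\check\gamma_2+\check\gamma_4$ on $M$. Hence $\langle\gamma_1,\check\gamma_3\rangle=\langle\gamma_3,\check\gamma_1\rangle=-2$, which is absurd. By (a), a longer chordless cycle gives a cycle in the Dynkin diagram.

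(c) A star with no further edge is singular. The last assertion follows from (a) and (L).
\end{proof}

\subsection{Curves on which the tangent bundle is not nef}

Let $Y$ be a closed orbit and $F$ the set of divisors containing it. Then $Z_F$ has an $L$-fixed point, so it is a spherical module $V$ of rank $r$. Hence $F=\Delta\setminus\{D\}$ with $d(D)=1$. We call $D$ a \emph{top}. The origin $y_D$ of $V$ is the $B^-$-fixed point of $Y$, and $V$ is the normal space to $Y$ there.

Roots in $\Sigma_F$ are called \emph{old}. We extend $e$ and $\deg_E$ by zero on $D$. Since $e$ is the order of vanishing along $Y$, we have
$$e(\sigma)\leq0\quad\text{for all }\sigma\in\Sigma.$$
Let $\nu_E$ be the highest weight of $V_E$. Its lowest weight is $d(E)D-E$. We call $V_E$ a \emph{quotient} if it is a quotient of $V$ as a module over the stabilizer of $y_D$.

We say that $\sigma$ \emph{absorbs} $E$ if $e(\sigma)=0$ and $\deg_E(\sigma)>0$. In that case $V_E$ is not a quotient. Otherwise the other summands would define a $G$-stable subbundle of the normal bundle. The pair $(e,\deg_E)$, ordered lexicographically, would then be an invariant valuation positive on $\sigma$.

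\begin{defi}
Let $D$ be a top, $\alpha$ a node of $D$, and $E$ a primitive vertex. Put $j=\langle\nu_E,\check\alpha\rangle$. The triple $(D,\alpha,E)$ is \emph{negative} if $j\leq-2$, or if $j=-1$ and $V_E$ is a quotient.
\end{defi}

\begin{prop}\label{curves}
If $T_X$ is not nef, one of the following holds.
\begin{description}
\item[(I)] There is a negative triple.
\item[(II)] There is a root $2\alpha=2D-E$, where $D$ is a top and $E$ is primitive.
\item[(III)] There are two tops $D,D'$, each primitive at the other, and a divisor $K$ of degree~1 with the following property. At $D$, the equation of $K$ is an invariant quadratic form on $V_{D'}$, or the highest component of a contraction $V_{D'}\times(V_{D'}^*\otimes V'')\to V''$ between two summands. The same holds with $D$ and $D'$ exchanged.
\end{description}
\end{prop}

\begin{proof}
Assume that (I) fails. The cone of curves of $\Pbb(T_X)$ is generated by $B^-$-stable curves. So there is a $B^-$-stable curve $C\subset X$ such that $\Omega_X$ has a summand of positive degree on the normalization $\Pbb^1$ of $C$. The sum of the summands of maximal degree $k\geq1$ contains a $B^-$-stable line subbundle $\mathcal M$ of degree $k$.

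Every vector field annihilates $\mathcal M$. So at a point $y_D\in C$ the fiber of $\mathcal M$ is a $B^-$-stable line in $V^*$. Its weight is $-\nu_E$ for some quotient $V_E$, and $\nu_E$ is dominant because (I) fails.

\step{The unipotent radical of $B^-$ acts non-trivially on $C$.} It acts through a single node $\alpha$. Sweeping $C$ by the corresponding $\SL_2$ gives a map $\Pbb^1\times\Pbb^1\to X$, and $\Oc(1)$ has degree $\langle\lambda_D,\check\alpha\rangle$ on the diagonal.

Suppose that the image is a surface. Then this degree is at least 2, so $2\alpha\in\Sigma$ and $\alpha$ moves $D$. The projection of $C\setminus D$ to $V$ is a line of lowest weight vectors, and its weight is a positive multiple of $\alpha$. This weight is primitive in $M$, so it equals $2\alpha$. This is (II).

Otherwise $C=\SL_2\cdot y_D\subset Y$. The conormal bundle of $Y$ restricts to a sum of bundles $S^n\Cbb^2\otimes\Oc(l)$, and $\mathcal M$ is the lowest line in one of them, with $l=k$. If $n=0$, then $j=-k$. If $n\geq1$, then $V$ has a weight pairing to $-n-k\leq-2$ with $\check\alpha$. The highest weight of the corresponding summand then has $j\leq-2$. Both cases give (I).

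\step{The unipotent radical acts trivially on $C$.} Then $C$ joins two points $y_D$ and $y_{D'}$. Moreover $C\setminus D$ is a line of lowest weight vectors in $V$, on which only one $f_K$ other than $f_D$ is non-zero. So this line lies in $V_{D'}$, and $C$ has degree~1.

The weights of $\mathcal M$ at the two ends give $\nu_E+k\lambda_D=\nu'+k\lambda_{D'}$ with $\nu'$ dominant. Thus $\nu_E-\lambda_{D'}$ is dominant for $L$. By the list of blocks, one of three things happens:
\begin{itemize}
\item $L'$ acts trivially on $V_{D'}$;
\item $E=D'$ and $V_E$ is self-dual, hence orthogonal because $\mathcal M$ is conormal to the orbits;
\item $E\neq D'$ and $V_E=V_{D'}^*\otimes V''$.
\end{itemize}
Let $K$ be, respectively, $E$, the quadratic form, or the contraction. Up to an element of the Weyl group fixing $C$ pointwise, $\mathcal M$ is spanned by the differential of $f_K$. Comparing weights shows that the same $K$ is obtained at $D'$.

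This differential is a section of $\Omega_X(d(K))|_C$. It vanishes to order $e(K)-1\leq1$ at each end and nowhere else. Since $k\geq1$, we get $d(K)=1$ and $e(K)=2$ at both ends. This is (III).
\end{proof}

Until Section~\ref{last} we fix a negative triple $(D,\alpha,E)$. Let $\Bc$ be the block of $E$. A \emph{factor} is a component of the Dynkin diagram of $L$ that acts non-trivially on $V_E$. Put $\delta(K)=\langle d(K)D-K,\check\alpha\rangle$. This equals $d(K)-1$ if $\alpha$ is an edge joining $D$ to $K$, and $\varepsilon_\alpha d(K)$ otherwise. We have
$$j=\delta(E)-h<0,\qquad h=\sum_\gamma m_\gamma\ell_\gamma .$$
Here $\gamma$ runs over the neighbors of $\alpha$ in the factors, $m_\gamma=-\langle\gamma,\check\alpha\rangle$, and $\ell_\gamma$ is the coefficient of $\gamma$ in the difference of the extreme weights of $V_E$.

One has $\ell_\gamma=3$ for the short node of $\Spin_7$ on $\Cbb^8$. One has $\ell_\gamma=2$ for the first node of $\Sp_{2q}$, for $S^2$, for an inner node of $\Lambda^2$, for the spinor nodes of $\Spin_{10}$ on $\Cbb^{16}$, and for $E_6$. For orthogonal vector representations $\ell_\gamma\leq2$. In all other cases $\ell_\gamma=1$.

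We shall use three remarks.
\begin{description}
\item[(R1)] If $h=2$ and $V_E$ has an invariant quadratic form $K$, then $\delta(K)=2j+2\leq0$. So $D$ is split.
\item[(R2)] If $D$ occurs in no root of a block, then $d\geq e$ on that block, so its vertices of degree~1 are primitive. By (B2), the same conclusion holds for the plain color of an end node $\beta$ of a component of type $A$, provided that $D$ occurs only in roots containing $\beta$.
\item[(R3)] If $h\leq\delta(E)+1$, no root absorbs $E$. This inequality holds each time we exhibit an absorbing root, so such a root rules out the case.
\end{description}

Two white nodes are \emph{linked} if they are neighbors or are joined by a chain of black nodes.

\begin{lem}\label{pred}
Let $\sigma$ be a mixed root with foot $\alpha$, whose head lies in a factor and moves a sink $H$ of $\Bc$. Suppose that the head is adjacent to an old edge, and that a color $A$ of this edge is an anchor of $\sigma$. Then $D$ is not plain, $h=2$, $E$ has two edges in $\Bc$, and $\sigma$ absorbs $E$.
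\end{lem}

\begin{proof}
The set $[\sigma]\cup\{A\}$ is a module, and no module has a mixed root with a plain foot.

Any other divisor negative in $\sigma$ is $G$-stable or is a color of the last node of a diagram $F_4$. By (L) and Lemma~\ref{edges}(a), it is not looped and has no partner in $[\sigma]\cup\{A\}$. So it would be a second negative sink, against Lemma~\ref{con}(c).

Hence $\sigma=H-A$ and $e(H)\leq e(A)$. All nodes of $A$ are adjacent to $\sigma$. The list leaves only $\mathrm P_1(N)$ with $N$ even and $A=E_{N-1}$, or (T) with $A=A_3$. The assertions hold in both cases.
\end{proof}

\subsection{When $D$ is looped}

Let $\sigma_0$ be the loop of $D$. Its negative part has degree at most 2, and contains a color of each node adjacent to $\sigma_0$. We begin with a situation that occurs several times.

\step{$(*)$} Suppose that $\Bc$ is $S^2\Cbb^p$ or $\Cbb^p\otimes\Cbb^q$, that $\alpha$ is adjacent to an end node lying in $\tau_i$, and that $c(D,\tau_i)\leq-2$. Then $d(E_i)\geq2$, so $\sigma_0=2D-E_i$. If $1<i=p-1$, the set $\{D,E_i,E_p\}$ is singular and proper. So $i=1$ and $d(E)=2$. Now $h>\delta(E)$ forces a triple bond. The set $\{D,E_1,E_2\}$ is singular, and we get $X_4$ or $X_5$.

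\step{Case 1: $\sigma_0=2\alpha$.} We need $h\geq3$, and every root pairs evenly with $\check\alpha$. By degree, the neighbors of $\alpha$ in $\Bc$ form a single node or a loop $\beta+\beta'$. Parity leaves only $S^2\Cbb^p$ with $m_\gamma\geq2$, which is $(*)$, or $\Bc=\Cbb^2$ in type $G_2$. In the latter case $\{D,E\}$ is singular. Then $2\alpha=2D-2E$ is not primitive in $M$, which is absurd.

\step{Case 2: $\sigma_0=\alpha+\alpha'$, and $\alpha$ is adjacent to a root $\tau$ of $\Bc$.} By (L), $\check\alpha$ and $\check\alpha'$ agree on all roots. In view of the shape of Dynkin diagrams, there are four possibilities.
\begin{itemize}
\item $\alpha$ and $\alpha'$ are adjacent to the same node of an edge or of a root of type $A$. Its colors fill the negative part of $\sigma_0$. It is an end of a factor of type $A$, and $h=1$.
\item They are adjacent to the two ends of a root of type $A$. Again there are no other neighbors, and $m_\gamma=1$. By (R1), $\Bc$ is an exterior block with $N\geq5$. A neighboring root $\tau_k$ is then adjacent to only one of $\alpha,\alpha'$, which is impossible.
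\item $\tau=2\beta$, and both are adjacent to $\beta$. This is $(*)$.
\item $\tau=\beta_i+\beta'_i$, and they are adjacent to one node each. There is no cap, as it would pair differently with $\check\alpha$ and $\check\alpha'$.
\end{itemize}
In the last possibility we may assume $m_\gamma=1$, by $(*)$. So $\alpha$ has a neighbor in each factor. The second one is the node of $E_p$, since a looped one would close a cycle. Thus $\sigma_0=2D-E_i-E_p$, and $d(E_i)=1$ gives $i=1$. The sink $E_p$ makes $\{D,E_{p-1},E_p\}$ singular, so $p=2$. The Dynkin diagram is a chain of five white nodes, with at most one black node attached to the middle. We get $X_{10}$ and $X_{11}$.

\step{Case 3: $\sigma_0$ is another loop, and $\alpha$ is adjacent to a root of $\Bc$.} A white neighbor $\gamma$ of $\alpha$ pairs to at most $-2$ with $\sigma_0$. It is an end of a component of type $A$, and $m_\gamma=1$. If $2\gamma\in\Sigma$, its color has degree at least 2 as in $(*)$. So in any case $\gamma$ is the only node adjacent to $\sigma_0$. Either $(*)$ applies or $h=1$.

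Now let all neighbors of $\alpha$ be black. At most one factor has black nodes, so there is a single $\gamma$. The inequality $m_\gamma\geq2$ occurs only for the spin loop and for the loop $C_3$ in $F_4$, and there $\gamma$ lies in no old root. So $\ell_\gamma=2$.

For $\Spin_{10}$, the support of $\sigma_0$ would be a chain $A_4$, which is not a loop. By (R1) there remains $\Lambda^2\Cbb^q$, with $\gamma$ between the nodes of $E_i$ and $E_{i+1}$. Then $\sigma_0=2D-E_i-E_{i+1}$ is of type $D_3$, and the degrees give $i=1$. A root $\tau_2=2E_2-E_1-E_3-D$ would have negative degree, so $q=5$. We get $X_{12}$.

\step{Case 4: $\sigma_0\neq2\alpha$, and $\alpha$ is adjacent to no root of $\Bc$.} Then $\alpha$ is linked to the node of a sink $H$. Either $m_\gamma\geq2$, or $\Bc=\Cbb^{2q}$ and $\gamma$ is its first node. In particular $\{D,H\}$ is not a module.

If $\sigma_0$ is the only root on $\{D,H\}$, this set is singular and $H=E$. For the loop $C_3$ in $F_4$ we get $X_1$. For the spin loop, $d(E)=2=h$. For $\alpha+\alpha'$, either $d(E)=2$ and $h=3$, which gives $X_2$, or both nodes are adjacent to that of $E$, which gives $X_3$.

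Otherwise there is a mixed root $\sigma$ with foot $\alpha$ and positive part $H$. By (L), $\sigma_0$ is $\alpha+\alpha'$ or the spin loop, and $\sigma$ is not of type $G_2$. A node of the factor adjacent to $\sigma$ is not an edge, by Lemma~\ref{pred}, and is not looped, by (L). So $\Bc=\{E\}$, $h=2$, and $\sigma=E-K$ with $d(K)=1$.

No old root involves $D$. Indeed the room left in $\sigma_0$ allows only the last two possibilities of Case~2, and these contradict (L) for $\sigma$. By (R2), $K$ is primitive. So $\sigma$ absorbs $E$.

\subsection{When $D$ is plain}

Two plain colors with linked nodes form a singular set unless they are the colors of a root. In the singular case $r=1$ and $\Sigma=\emptyset$, so $X$ is horospherical of rank~1. We exclude this from now on.

\step{Case 1: some $m_\gamma\geq2$, or $\Bc=\Cbb^{2q}$.} If $\gamma$ lay in an old root $\tau$, then $D$ would be a sink of the proper set $[\tau]\cup\{D\}$ with coefficient $\leq-2$. So $\alpha$ is linked to the node of a sink $H$, and is the foot of a mixed root $\sigma$ with positive part $H$. In type $G_2$ the set $\{D,H\}$ is singular and $e(\sigma)=1$, which is absurd.

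Suppose that a node of the factor is adjacent to $\sigma$. By Lemma~\ref{pred} it lies in a loop $\beta+\beta'$, and (L) forces type $F_4$ and $\Bc=\Cbb^2\otimes\Cbb^3$. Then $\Bc\cup\{D\}$ is singular and $e(\sigma)=e(E_2-E_1)=1$, which is again absurd.

So $\Bc=\{E\}$ and $\sigma=E-K$ with $d(K)=1$. If $K$ is $G$-stable or split, then $\{D,E,K\}$ is singular, so $K$ is primitive. Otherwise $K$ is plain by (L), and primitive by (R2). In both cases $\sigma$ absorbs $E$.

From now on all $m_\gamma$ are 1. Several cases will lead to the following situation, treated at the end.
\begin{description}
\item[(U)] $h=2$, $d(E)=1$, and there is a root $\sigma=D+x-K$ of type $A$, where $x\in\Zbb\Bc$ has the multidegree of $E$, $d(x)=0$, and $K$ is a divisor of degree~1.
\end{description}

\step{Case 2: some $\ell_\gamma\geq2$.} Let $\gamma$ be the first node of a symplectic factor. The colors of this factor together with $D$ form a proper set with sink $D$. If there is a cap, $D$ is negative in two roots. In (Sp), $D$ is negative in $\beta_1$, and no module has such a component with a negative sink. Both contradict Lemma~\ref{con}.

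Let $\gamma$ be the white node of a loop $\tau$. Then $c(D,\tau)\leq-2$, so $D$ is not a sink of $[\tau]\cup\{D\}$. Hence $\tau=2\gamma$ and $\gamma$ is the foot of a mixed root with head $\alpha$. Parity gives $\Bc=S^2\Cbb^2$, against (R1).

Let $\gamma$ be black, in $\Lambda^2\Cbb^q$ or $\Spin_{10}$. It does not lie in two loops, by Lemma~\ref{con}(c) for the sink $D$. So it lies in $\tau_{p-1}$, and $\alpha$ is linked to the node of $E_p$. We are in (U) with $x=E_p-E_{p-1}$.

By (R1) there remain the exterior blocks with $N\geq5$ and $\gamma=\beta_i$ inner. Then $\sigma=\alpha+\beta_i$ is a root. If $\tau_{i-1}$ and $\tau_i$ both exist, $\{D,E_{i-1},E_i,E_{i+1}\}$ is singular and proper. So $\Bc=\mathrm P_3(N)$ and $i=N-2$. The color $E_{N-1}$ is already an anchor of $\tau_{N-3}$, so the color of $\tau_*$ negative in $\sigma$ is $E_N$. We are in (U) with $x=E_{N-2}-E_{N-3}-E_N$.

\step{Case 3: $\alpha$ has neighbors $\gamma,\gamma'$ in two factors, $h=2$ and $d(E)=1$.} By (R1), $V_E$ is neither $\Cbb^2\otimes\Cbb^2$ nor the symplectic $\Cbb^2\otimes\Cbb^{2q}$.

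\emph{Suppose that $\Bc=\Cbb^p\otimes\Cbb^q$.} If both nodes are looped, Lemma~\ref{con}(c) shows that $\alpha$ is the head of a mixed root with foot one of them. Then one factor has rank 1, so $\gamma+\gamma'=\tau_1$, and the mixed root contradicts (L).

Hence $\gamma'=\beta'_i$ and $\alpha$ is linked to the node of $E_p$. Applying (L) to the root $\sigma$ with colors $D,E_p$ gives $i=p-1$. If $\sigma$ is of type $A$, we are in (U) with $x=E_p-E_{p-1}$. Otherwise $\alpha$ is its head, the type is $F_4$, and $\{D,E_1,E_2\}$ is singular. We get $X_{13}$.

\emph{Suppose that $\gamma,\gamma'$ are edges.} By Lemma~\ref{con}(c) again, there is a mixed root with head $\alpha$ and foot, say, $\gamma$. One factor has rank~1. If $\gamma,\gamma'$ share a color, then $[\gamma]\cup[\gamma']\cup\{D\}$ is singular and proper. Otherwise $\Bc=\mathrm P_3(5)$ and $\{\gamma,\gamma'\}=\{\tau_1,\tau_*\}$. If $\gamma'=\tau_*$, it has the two anchors $D$ and $E_3$. If $\gamma'=\tau_1$, the set $\{D,E_1,\dots,E_4\}$ is singular and proper. All of these are impossible.

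\emph{Suppose that only $\gamma'$ is an edge.} Then $\alpha$ is linked to the node of a plain vertex $H$, and there is a root $\sigma$ with colors $D,H$. It has a split anchor. It is therefore of type $A$, since no module has a mixed root with a plain foot.

If $\Bc=\mathrm P_3(N)$ and $\gamma$ is the node of $E_N$, this anchor is $E_1$. Then $\{D,E_1,E_{N-2},E_{N-1},E_N\}$ is singular and proper.

In the other cases we can choose $H$ so that its node is adjacent to an edge $\gamma_0$. Two anchors of $\sigma$ must be partners, and the edge joining them is then short, hence equal to $\gamma'$. So some anchor $K_1$ has exactly the nodes $\gamma_0$ and $\gamma'$. The pair $(H,K_1)$ is one of
$$(E_N,E_{N-2})\text{ in }\mathrm P_1,\mathrm P_2;\qquad(E_{N-1},E_{N-3})\text{ in }\mathrm P_3;\qquad(H_1,A_1)\text{ in (T)};\qquad(E_N,E_{N-3})\text{ in }\mathrm P_2.$$
In the first three cases, $d(\gamma_0+\gamma')=0$ gives $d(H)=d(K_1)$, and we are in (U) with $x=H-K_1$. In the last case $d(H)-d(K_1)=-d(E_{N-1})$. So $\sigma=D+H-K_1$, which absorbs $E$.

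\step{The situation (U).} If $K$ is primitive, it differs from $E$ by (L), and $\sigma$ absorbs $E$. We examine when this can fail.

Let $K$ be $G$-stable or split. If $\Bc$ is of type (J), then $\Bc\cup\{D,K\}$ is singular, so $K$ is primitive. Otherwise $\sigma$ already has a split anchor. So $K$ is its partner along $\gamma'$, and $\gamma'$ is short. The shape of the Dynkin diagram leaves only $K=E_1$ in $\mathrm P_1(4)$, which is primitive.

In the remaining cases $K$ is plain, by (L). It is the primitive vertex $E_N$ of $\mathrm P_3$, or the color of a further neighbor of $\alpha$. In the second case (R2) applies unless $K\in\Bc$. Then $\Bc$ is of type (T) and $K=H_2$. The root with colors $D,H_2$ is $D+H_2-H_1-A_2$, and $\Bc\cup\{D\}$ is singular. We get $X_{21}$.

\subsection{When $D$ is split}\label{split}

Let $P$ be the partner of $D$ along $\alpha$. We have $r\geq2$.

Suppose $r=2$. Then $P$ is an invariant, and it is primitive because $e(\alpha)\leq0$. So $\Bc=\{E\}$ and $\alpha=D+P-nE$. A mixed root would contradict $d(\Sigma)=0$, and Lemma~\ref{con}(a) gives $d(P)=1$. If $n=2$, then $h=1$. If $n=1$, then $d(E)=2$ and $h=3$, which is (a).

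Now let $r\geq3$. If $\Delta$ is a star, its only top is the center, and $h=0$. If $D$ has three or more edges, the degrees show that there are exactly three, of the form $D+P_i-P_j-P_k$. The only possible neighbor of such an edge is a short edge $P_jP_k$, so $h\leq1\leq\delta(E)$.

So $D$ has at most one other edge $\alpha'$, with partner $P'$. If there is none, we put $P'=0$. The following facts hold at any split top with at most two edges, and are symmetric in $\alpha,\alpha'$.

\begin{description}
\item[(S1)] If $\alpha'$ exists, then $\alpha+\alpha'=2D-\rho$ with $\rho$ effective of degree~2. By (B2) and (L), $P'$ is primitive if $\rho$ contains no vertex of its block.

\item[(S2)] $D$ has coefficient $-1$ in the old edges at $P$ and $P'$. It occurs in at most one other old root. It is an anchor of that root, which is adjacent to both $\alpha$ and $\alpha'$. It does not occur in a block containing neither $P$ nor $P'$.

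\item[(S3)] $D$ does not occur in a cap. So $\alpha$ is adjacent to a cap $H-H_0$ only if $P=H_0$.

\item[(S4)] If $P$ has two edges in its block, it lies on a triangle. If the triangle is in the block, then $\alpha$ is long. Otherwise the triangle is $DPP'$, and $d(P)\geq2$.
\end{description}

For (S2) we use Lemma~\ref{con}(d). We must exclude that $D$ is negative in a mixed root $\tau$ whose foot is an edge at $P$. In that case $\alpha$ would be adjacent to the head, and $[\tau]\cup\{D\}$ would be singular and proper. For (S3), the two anchors $D,H_0$ would have to be partners, and no node pairs to $-2$ with a cap. For (S4), the sum of the two old edges at $P$ is $2P-2D$ minus a non-zero effective divisor.

\step{Step 1: an edge at $D$ has a looped neighbor.} Call this edge $\alpha$ for the moment. The loop pairs to at most $-2$ with $\check\alpha$, so $D$ and $P$ are both anchors of it. Hence its block is of type (J), $P=E_p$, and $\alpha'$ does not exist.

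If this block is $\Bc$, then $h=2$ and $d(E)=1$. We get $\alpha=D+E_p-E_{p-1}-K$ with $d(K)=1$. By (R2), $\alpha$ absorbs $E$. So looped neighbors can occur only if $\Bc$ contains no partner of $D$.

\step{Step 2: an edge at $D$ has two anchors $Q,Q'$.} Call it $\alpha$ again. If $Q,Q'$ are not partners, then $\Delta=\{D,P,Q,Q'\}$. Both $\{D,P,Q\}$ and $\{D,P,Q'\}$ are modules, so $h\leq1\leq\delta(E)$.

So $Q,Q'$ are joined by a short edge. Suppose that $Q$ has another edge $QR$. It is adjacent to $\alpha$ by a simple bond, so $R$ is not a partner of $D$ or $P$. Hence $D$ and $P$ are anchors of these two edges, one each. The set $\{D,P,Q,Q',R\}$ is singular, and we get $X_{17}$.

Otherwise $QQ'$ is the edge of a block $\mathrm P_1(3)$. Apart from this case, each edge at $D$ now has at most one anchor.

Note that a plain neighbor of $\alpha$ is either the head of a mixed root with foot $\alpha$, or the node of an anchor. In the second case the bond is simple, and the adjacent black nodes form a chain of type $A$.

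\step{Step 3: $\alpha$ is the foot of a mixed root $\sigma$ whose head lies in a factor.} Let $H$ be the color of the head.

\emph{(3a) Type $G_2$.} Here $H=E$. Write $\{D,P\}=\{Z,Z'\}$ with $Z$ negative in $\sigma$. Then $Z$ has no other edge.

If $Z'$ has another partner $Q$, the set $\{D,P,E,Q\}$ is singular (take the function equal to 2 on $Z,E$ and to 1 elsewhere). Then $d(Z)=d(E)=2d(Z')$. So $Z=P$, and $\sigma=E-P$ absorbs $E$.

Otherwise some $G$-stable $K$ is negative in $\alpha$ or $\sigma$, and $\{D,P,E,K\}$ is singular. We get $d(P)=1$ and $\alpha+\sigma=Z'-K$. These are (b) and (c).

\emph{(3b) $H$ is not a sink of $\Bc$.} Then the head lies in an old root of type $A_2$, in which both $D$ and $P$ are negative. In a tensor block $\mathrm P_3(N)$ with $N\geq5$, the node $\alpha$ would also be adjacent to $\tau_{N-4}$, which no Dynkin diagram allows. So $\Bc$ is an exterior $\mathrm P_1(N)$ with $N\geq3$, and
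$$\alpha=D+E_N-E_{N-1}-R,\qquad\sigma=E_{N-1}-E_{N-2}-R',$$
where $R,R'$ are effective and lie outside $\Bc$.

In some order, the two differences have the multidegrees of $E_1$ and $E_2-E_1$. The corresponding remainders have degrees $d(E_1)$ and $d(E_2)-d(E_1)$. Since $d(E)=1$, we get $d(E_1)=1$. If $\alpha'$ exists, it is adjacent to $\tau_{N-2}$, so $\rho$ lies in $\Bc$. By (S1), (S2) and (R2), a remainder of degree 1 is thus primitive. So one of the two roots absorbs $E$.

\emph{(3c) $H$ is a sink and $\Bc\neq\{H\}$.} By Step~1 and (L), the head is adjacent to an old edge. Let $A$ be its color that is negative in $\sigma$. If $A$ is an anchor, Lemma~\ref{pred} applies, and $\delta(E)\geq1$ by (S4). Otherwise this edge is $PA$. Then $\{D,P,A,H\}$ is singular and $e(\sigma)=1$, which is absurd.

\emph{(3d) $\Bc=\{E\}$.} Then $\sigma=E-K$, where $d(K)=1$ and $K$ is not primitive. Let $\Bc_0$ be the block of $K$.

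If $\alpha'$ is adjacent to the head, then $K=P'$ and $\rho=2E$, against (S1). By (L), $K$ is not looped. If $K$ is plain, then $\{D,P,E,K\}$ is singular and $K$ is primitive. Two possibilities remain.

Suppose that $K$ is a color of an edge $\beta=KK_1$ adjacent to $\alpha$. Then $K$ is an anchor of $\sigma$ and has no other edge. So $K_1$ is negative in $\alpha$. Since $K$ is neither primitive nor an anchor of an old root, $K_1$ has a second edge in $\Bc_0$. That edge is not adjacent to $\alpha$, so it is $K_1P$.

If $P$ had a further edge in $\Bc_0$, then (S4) would give $\Bc_0=\mathrm P_1(5)$ and $d(K_1)=d(P)+d(P')-1\geq2$. This is impossible, as $\rho\geq E+K_1$. Moreover $P$ is not an anchor, since $\alpha$ has no third neighbor. Hence $\Bc_0=\mathrm P_1(4)$ and $(P,K_1,K)=(E_1,E_2,E_3)$. We have $E_4\neq P'$, since $\rho$ has no room for another color of $\beta$. The sink $E_4$ makes $\{D,E,E_1,\dots,E_4\}$ singular, and we get (g).

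Suppose that $K$ is $G$-stable. Then $\alpha$ has no second neighbor. Since $K$ is negative in an old root $\tau$, we have $\Delta=\{D,P,E,K\}\cup[\tau]$. By (R2), $D$ occurs in $\Bc_0$. As $\alpha$ is adjacent to no old root, $P$ is a split vertex of $\Bc_0$ that is negative in no old root. So $\Bc_0=\mathrm P_1(3)$, with or without a cap.

If $\alpha'$ existed, degrees and (S3) would give $\alpha'=D+P'-P-K$. Then $K$ would be negative in two roots of the proper set $\Delta\setminus\{E\}$. So $\alpha'$ does not exist, and we get (f).

\step{Step 4: a plain sink $H$ of $\Bc$ is an anchor of $\alpha$.} In type (J) we would have $h=1\leq\delta(E)$. So $H$ is also an anchor of an old edge $\tau$, and $\Delta=\{D,P,H\}\cup[\tau]$. The block $\mathrm P_1(4)$ with $P=E_1$ would give a cycle. So $\Bc=\mathrm P_1(3)$ and $h=1$.

Hence $E=P$ and $d(P)=1$. We have $\alpha=D+P-Q-H$ and $\tau=P+Q-D-H$, and all degrees are 1. Without $\alpha'$ this is (d). Otherwise $\alpha'=D+Q-P-H$, and we get $X_{16}$.

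\medskip
After these steps, every neighbor in a factor of the node of our triple lies in an old root, and is not the head of a new one. So $\Bc$ contains a partner of $D$. \emph{We now name the edges at $D$ so that $P\in\Bc$; the node of the triple may be $\alpha$ or $\alpha'$.}

A foot has at most one neighbor outside its mixed root, and this neighbor is an end of a chain of type $A$, attached by a simple bond. For this reason no head of a new root occurs in the formulas below. For $\Spin_9$ and for the capped $\Cbb^2\otimes\Cbb^{2q}$, only the old head can be a neighbor, and $h=1$.

\step{Step 5: $PP'$ is an edge and $P'$ has a further old edge $\gamma=P'R$.} By Lemma~\ref{edges}, $\gamma$ is long and is joined to $\alpha$ by a double bond. A further edge at $P$, or a block (Sp), would put a second double bond in this component. So $P$ is an end of the path of edges in a tensor block.

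We claim that $\alpha$ has no anchor $K$. If $K$ is a partner of $R$, the edge $RK$ has the three neighbors $\alpha$, $\alpha'$ and $PP'$, in a component with a double bond. Otherwise the sink $K$ makes $\{D,P,P',R,K\}$ singular. Then $\Bc=\mathrm P_1(4)$ and $d(K)=2d(P')-2\geq2$, although $\rho\geq R+K$.

So $\alpha=D+P-P'$ and $e(P)\leq e(P')$. There are three possibilities.
\begin{itemize}
\item $P=E_1$ in $\mathrm P_1$. The factor of $\gamma$ acts only on $V_{P'}$, and $h=2\leq d(P')$.
\item $P=E_{N-1}$ in $\mathrm P_1(N)$, $N$ odd. That factor acts only on $V_{E_2}$, and $\alpha$ absorbs $E_2$.
\item $P=E_{N-1}$ in $\mathrm P_2$. The sink $E_N$ makes the proper set $\{D,P,P',R,E_N\}$ singular.
\end{itemize}
The node $\alpha'$ is adjacent at most to the edge following $\gamma$, so it has $h\leq1\leq\delta(E)$.

By Lemma~\ref{edges}, each partner of $D$ in $\Bc$ is from now on an invariant, an end of a path of edges, or a vertex of a triangle of $\Bc$. Both lie on the same path only if it is a single edge. For $\mathrm P_1(3)$ this gives $h=0$.

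\step{Step 6: the block (Sp).} Let $P$ be $C_1$ or $C_2$. Then $\alpha$ has a neighbor in each factor. This forces $q=2$, with $\alpha$ adjacent to $\beta_2$ and no double bond at $\alpha$. So $P=C_1$, $p=3$, and $\alpha$ is adjacent to $\beta'_1$. Now $C_3$ or $C_4$ is negative in $\alpha$. The first gives a double bond, and the second gives a cycle. The case $P=C_3$ gives a double bond with $\beta_1$.

If $P=H'$, then $C_1$ is negative in $\alpha$, since $C_3$ would give a cycle. So $D$ is an anchor of $\beta_1$, and $\{D,C_1,\dots,C_4\}$ is singular and proper.

Hence $C_5$ is the only partner in $\Bc$, and $\alpha$ is adjacent to $\beta_2$. None of $C_1,C_2,C_3$ can be negative in $\alpha$. So $\alpha$ has no other neighbor in $\Bc$, $\alpha'$ has only $\beta'_2$, and $h=1\leq\delta(E)$.

\step{Step 7: the blocks (T) and $\Spin_8$.} Suppose that $P=A_1$ (or, symmetrically, $A_2$). Then $\beta_0+\beta_1=2A_1-H_1-2D$. So $d(A_1)\geq2$ and $d(A_3)\geq2$. As $A_2$ and $A_3$ are negative in $\alpha$, there is no $\alpha'$. Thus $h\leq1\leq\delta(E)$.

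Suppose that $P=A_3$. Then $h=1$ for $\alpha$. If $\alpha'$ exists, then $\rho=A_1+A_2$ and $\alpha'=D+P'-A_3$. It has $h=2$ on $V_{A_i}$ only if $m_{\beta_i}=2$ or $\beta_i$ is the foot of a cap. Then $P'$ is the invariant on that side, and $\alpha'$ absorbs $A_i$.

Suppose finally that the partners in $\Bc$ are invariants. If an edge at $D$ is adjacent to the head of a cap, its only anchor is there, and $h\leq1$. Otherwise an edge at $D$ with a neighbor in $\Bc$ has an anchor $A_i$. It is then adjacent to the two roots in which $A_i$ is positive, and its two colors are anchors of these roots, one each.

If $i=3$, then $h=1$. If $i=1$, say, then $\alpha=D+H_1-A_1-P'$ and $D$ is an anchor of $\beta_0$. As $e(\alpha)\leq0$, the edge $\alpha'$ exists. It is adjacent to $\beta_0$, so its anchor is $A_2$ and $P'=H_2$. The set $\Bc\cup\{D\}$ is singular, and we get $X_{19}$ and $X_{20}$.

\step{Step 8: $\Bc=\mathrm P_3(N)$, and $E_{N-2}$ or $E_{N-1}$ is a partner of $D$.} If $N=3$, then $h=1\leq\delta(E)$. Let $N\geq5$. Note for later use that $E_1$ and a color of $\tau_*$ cannot both be partners, as this gives a cycle.

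Let $P=E_{N-2}$. Then $\alpha$ is adjacent to $\tau_{N-4}$ and $\tau_*$, and $\alpha'$ is adjacent to $\tau_{N-3}$. A partner $P'\in[\tau_*]$ would give an inner double bond in a chain of five nodes. The vertex $E_{N-1}$ is an anchor of $\tau_{N-3}$, hence not of $\alpha$. Therefore
$$\alpha=D+E_{N-2}-E_{N-3}-E_N-P'.$$
As $e(\alpha)\leq0$, the edge $\alpha'$ exists, and $P'$ is primitive by (S1). If $D$ were an anchor in $\Bc$, we would get a cycle. So $h\leq1$, except for $(\alpha,E_2)$, where $h=2$ and $\alpha$ absorbs $E_2$.

Let $P=E_{N-1}$. Then $\alpha$ is adjacent to $\tau_{N-3}$. Its anchor is $E_{N-3}$, because $E_{N-2}$ is an anchor of $\tau_*$. So $D$ is an anchor of $\tau_{N-4}$. Without $\alpha'$, the edge $\alpha=D+E_{N-1}-E_N-E_{N-3}$ absorbs $E_2$, and $h=1$ for $E_N$.

If $\alpha'$ exists, it is adjacent to $\tau_{N-4}$, hence not to $\tau_*$. So $P'=E_N$. The anchor of $\alpha'$ is $E_{N-4}$. Since neither $D$ nor $P'$ is negative in $\tau_{N-5}$, this forces $N=5$. The set $\Bc\cup\{D\}$ is singular, and we get $X_{19}$ and $X_{21}$.

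\step{Step 9: $P$ is the only partner in a block (P), is an end of a path, and is not an anchor.} Let $\beta=PQ$ and $\gamma=QR$ be the first edges of the path; $\gamma$ may be absent. Then $\alpha$ is adjacent to $\gamma$, and $\alpha'$ to $\beta$.

If $D$ is not an anchor in $\Bc$, there are no other neighbors. So $h\leq1$, with $h=0$ for $(\alpha,P)$. Hence $D$ is an anchor of a root $\tau$ of $\Bc$. By (B3) and Lemma~\ref{con}(d), $P$ is not primitive. Since $\tau$ is adjacent to $\alpha$, it equals $\gamma$ or lies in the factor of $\beta$.

Suppose that $\alpha'$ exists. It is adjacent to $\beta$ and $\tau$, so $\tau=\gamma$. Then $d(\beta+\gamma)=0$ gives $d(Q)\geq2$. But $\rho$ contains $Q$, coming from $\alpha$, and a color of $\gamma$, coming from $\alpha'$. So $\alpha'$ does not exist.

Let $\tau=\gamma$, so that $m_\gamma=2$. Suppose that $\alpha$ has an anchor $K$. It is not a partner of $R$, as neither $D$ nor $P$ would be negative in the edge $RK$. So $\{D,P,Q,R,K\}$ is singular and $\Bc=\mathrm P_1(4)$. But then $K=E_4$ is negative in two roots of the proper set $\{D,P,Q,K\}$. Thus $\alpha=D+P-Q$ and $e(P)\leq e(Q)$. This means $\Bc=\mathrm P_1(N)$ with $N$ odd, and $\alpha$ absorbs $E=E_2$.

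Let $\tau$ lie in the factor of $\beta$. Its color negative in $\alpha$ is the other end of the path, or $R$. In the second case $\gamma$ is short and alone in its factor. In both cases $\Bc=\mathrm P_1(N)$ with $N$ odd, $P=E_{N-1}$ and $\tau=\tau_1$. We need $d(E_2)=1$. Then
$$d(P)=1,\qquad d(Q)=d(E_1),\qquad d(E_N)=d(E_1)-1.$$
But $d(\alpha)=0$ gives $d(Q)=1$, so $d(E_N)=0$. This is absurd.

\step{Step 10: $P$ is the invariant of $\mathrm P_1(N)$ or $\mathrm P_2(N)$.} If $\alpha$ is adjacent to the head of a cap, then Step~2 and (S3) give $h\leq1\leq\delta(E)$. Otherwise $\alpha$ is adjacent to the root $\tau$ in which $E_N$ is negative. If $D$ occurs in $\tau$, then $\tau$ is an edge, and either $m_\tau=2$ or $\tau$ is the foot of a cap.

\emph{(10a) $\tau$ is an edge at $P'$.} Then $\Bc=\mathrm P_1(N)$ and $P'=E_{N-1}$. If $D$ were an anchor in $\Bc$, we would get a cycle or a second double bond. So the triple is on $\alpha$, with $h=2$ and $d(E)=1$. Write $\alpha=D+P-P'-R$.

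If $N$ is even, then $E=E_2$ and $d(R)=d(E_2)-d(E_1)$. So $R=0$ and $\alpha$ absorbs $E$. If $N$ is odd, then $d(R)=d(E_1)$, and $\rho\geq R+E_{N-2}$ forces $N=3$. The set $\Bc\cup\{D,R\}$ is singular, and we get (g).

\emph{(10b) $D$ is an anchor of $\tau$.} Without $\alpha'$ we have $\alpha=D+P-Q$, where $\tau$ is the only edge of $Q$. Then $e(P)\leq e(Q)$ gives $\mathrm P_1(N)$ with $N$ even, and $\alpha$ absorbs $E$.

If $\alpha'$ exists, it is adjacent to $\tau$. So $\tau$ is alone in its factor, $N\leq4$, and $\rho$ consists of colors of $\tau$. Let $N=4$. As $E_3$ cannot be an anchor twice, $E_2$ occurs in $\rho$, and $d(E_2)=1$. Then $d(\tau_1+\tau_2)=0$ shows that $D$ does not occur in $\tau_1$. So $\tau_1$ is adjacent to neither $\alpha$ nor $\alpha'$, although $E_2$ occurs in $\rho$. This is impossible. Hence $N=3$ and $\rho=E_1+E_2$. The set $\Bc\cup\{D,P'\}$ is singular, and we get $X_{17}$.

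\emph{(10c) $D$ does not occur in $\tau$.} A negative triple then requires $D$ to occur in a second root $\tau'$ of $\Bc$, which is adjacent to $\alpha$. The only pair with $h>\delta$ is $(\alpha,E_2)$, with $h=2$.

Suppose that $D$ is an anchor of $\tau'$. Then $P'\notin\Bc$, and $\alpha=D+E_N-Q-P'$ with $Q\in[\tau]\cap[\tau']$. If $\alpha'$ exists, it is adjacent to $\tau'$. In that case $\rho$ lies in $\Bc$, $d(Q)=1$ and $P'$ is primitive.

For $Q=E_{N-2}$, the inequality $e(\alpha)\leq0$ shows that $\alpha'$ exists. For $Q=E_{N-3}$ in $\mathrm P_2$, we have $d(Q)=d(E_{N-2})+d(E_{N-1})\geq2$, so $\alpha'$ does not exist. In both cases $\alpha$ absorbs $E_2$.

Suppose that $\tau'$ is an edge at $P'$. Then $\rho$ is the sum of the other color of $\tau'$ and a color $Q$ of $\tau$. To avoid a cycle we need $P'=E_{N-1}$ in $\mathrm P_2$, or $P'=E_1$ in $\mathrm P_1(N)$ with $N$ even. The first is excluded by $d(E_{N-2})\geq2$.

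If $Q=E_{N-2}$, then $\alpha$ is adjacent to $\tau_{N-3}$, so $N=4$. Then $\alpha=D+E_4-E_1-E_2$ absorbs $E_2$. Let $Q=E_{N-1}$. For $N\geq6$, the set $\{D,E_1,E_{N-3},\dots,E_N\}$ is proper and singular (take the function equal to 2 on $E_{N-1},E_N$ and to 1 elsewhere). For $N=4$ we get $X_{18}$.

This completes case (I) of Proposition~\ref{curves}.

\subsection{The other curves}\label{last}

\step{Case (II).} By (L), the block $\Bc$ of $E$ is $S^2\Cbb^p$ with $p\geq1$, and the only possible neighbor of $\alpha$ is $\beta_1$. The only new root is $2\alpha$.

If $p=1$ or the bond is simple, then $\Delta$ is a module. Its primitive vertices have degree~1, by (B3) and Lemma~\ref{con}(a). So $X$ is a projective space. Otherwise $\Bc\cup\{D\}$ is singular. A double bond gives the diagram of $Gr(p,2p+1)$ under $\SO_{2p+1}$. These varieties have nef tangent bundle. There remains the triple bond, which gives $X_4$.

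\step{Case (III).} Let $\Bc$ be the block of $D'$ at $D$, and $\Bc'$ the block of $D$ at $D'$. By the list, either $K$ is an invariant of $\Bc$, or $K$ is joined to $E_2$ by an edge. The second case means that $K=E_3$ in $\mathrm P_1(4)$, or $K=E_1$ in $\mathrm P_2$ or $\mathrm P_3$ with $N\geq5$. The edge $KE_2$ is then old at both tops, so $\Bc'$ is of the same sort.

We first exclude this second case. If $\Bc=\mathrm P_1(4)$, the second edge of $E_2$ in $\Bc'$ must be $E_2D$. The edge $D'+E_2-K-D$ gives $d(E_2)=1$. Then the edge $E_2+K-D-D'-E_4$ has negative degree.

Otherwise the two blocks have the same type, as they contain the same path after removing $D$ and $D'$. For $\mathrm P_3$, the split color $E_{N-2}$ is an anchor of both roots $\tau_*$. For $\mathrm P_2$, three edges meet at $E_{N-2}$. So $DD'$ is an edge, joined to $\tau_{N-3}$ by a double bond. The sink $E_N$ then makes the proper set $\{E_{N-3},E_{N-2},D,D',E_N\}$ singular. Both are impossible.

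So $K$ is an invariant at both tops, and hence is $G$-stable. It is negative in a root $\tau$ of $\Bc$ with $D'\in[\tau]$, and in a root $\tau'$ of $\Bc'$ with $D\in[\tau']$. Lemma~\ref{con}(c) gives
$$\Delta=[\tau]\cup[\tau']\cup\{K\}.$$
This rules out the block $\Spin_8$. By (R2), $D$ occurs in a root of $\Bc$, and $D'$ occurs in a root $\kappa$ of $\Bc'$. If $D$ is split, then $\Bc$ contains one of its partners by Lemma~\ref{con}(d), and so $D'$ is split too.

\emph{Suppose that $D'$ is looped.} Assume first that $\tau$ is mixed, so that $\Bc$ is $\Spin_9$ or the capped $\Cbb^2\otimes\Cbb^{2q}$. The foot of $\tau$ is adjacent to $\kappa$. For $\Spin_9$ no root allows this.

For $\Cbb^2\otimes\Cbb^{2q}$, no node of $D$ is adjacent to the foot, since $D$ would then occur in both roots and $d(K)\leq0$. So $\kappa$ contains the head. This forces $q=2$, and $\kappa$ pairs to $-2$ with the foot. By (L) it does the same with the other node of $D'$, which requires a second double bond.

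Hence $\tau=2D'-D-K$ is a loop. If $D$ were plain, $\kappa$ would be of type $A$. The white nodes of $\tau$ have total multiplicity at least 2, so $\langle\tau,\check\kappa\rangle\leq-2$. But (L) gives $\langle\tau,\check\kappa\rangle\geq-1$. So $D$ is looped, and by symmetry $\tau'=2D-D'-K$. In the list of loops this happens only if both are of the form $2\alpha$, both $\alpha+\alpha'$, both of type $D_3$, or both of type $D_5$. We get $X_6,\dots,X_9$.

\emph{Suppose that $D,D'$ are plain.} Write $[\tau]=\{D',Q\}$ and $[\tau']=\{D,Q'\}$.

Let $Q=Q'$. Then the two roots have the same black nodes. If there are none, we get (e). Otherwise the nodes of $D,D'$ are linked, so they support a third root. This forces type $D_4$. By degree the third root is $D+D'-Q-K$, and we get $X_{14}$.

Let $Q\neq Q'$. Then an end of $\tau$ is adjacent to an end of $\tau'$. These two nodes support a root, so there are no black nodes. By Lemma~\ref{con}(c), the bond is simple and $K$ does not occur in this root. We get (h).

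\emph{Suppose that $D,D'$ are split.} Let $\beta=D'Q$ be $\tau$ itself, or its foot if $\tau$ is a cap. Define $\beta'=DQ'$ in the same way. Property (S3) holds at both tops, as its proof does not depend on the number of edges.

Let $Q=Q'$. If $DD'$ is not an edge, we get (f). Otherwise degrees and (S3) show that this edge is $D+D'-Q-K$. Apply Lemma~\ref{con}(c) to it together with $\tau$, and then with $\tau'$. This excludes caps, and we get $X_{15}$.

Let $Q\neq Q'$. Since $\Bc$ contains a partner of $D$, some edge joins $\beta$ to $\beta'$. So they are adjacent nodes. By (S3) there is no cap, so $K$ is an anchor of both. By Lemma~\ref{con}(c), $K$ occurs in no other edge.

Suppose that the graph is a triangle with a fourth vertex $R$ attached. Then $\beta+\beta'=R-2K$, so $d(R)=2$. But two sides of the triangle have a sum of the form $2Z-R-K$, whose degree is odd. So the graph is a path. The bond between $\beta$ and $\beta'$ is simple, since otherwise the long one has two anchors. We get (i).

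Theorem~\ref{classif} is proved. \qed

\section{Homogeneous varieties}\label{s3}

The next statement is the spherical case of the Campana--Peternell conjecture. The horospherical case is due to Q.~Li \cite{Li}, and a proof of the whole conjecture is given in the recent preprint \cite{JL}. We give a short argument that does not depend on it, using Kawamata's method of minimal log canonical centers.

\begin{prop}\label{nef}
A smooth projective spherical variety with nef tangent bundle is homogeneous.
\end{prop}

We use two known results.
\begin{itemize}
\item The general $G$-orbits in the cotangent bundle of a spherical variety are coisotropic \cite{Kn90,Ti}.
\item Let $(Z,\Theta)$ be a projective log canonical pair, $W$ a minimal log canonical center, and $A$ a Cartier divisor with $A-K_Z-\Theta$ ample. Then $W$ is normal, and $H^0(Z,A)\to H^0(W,A)$ is surjective \cite[Th.~9.1 and 11.1]{Fu}.
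\end{itemize}

\begin{proof}
Put $n=\dim X$. Let $\zeta$ be the tautological class on the bundle $\Pbb$ of lines in $T^*X$. It is nef, $H^0(\zeta)=H^0(T_X)$, and $-K_\Pbb=n\zeta$.

\step{The class $\zeta$ is big.} Let $\mu:T^*X\to\gf^*$ be the moment map, $\mathcal N$ the closure of its image, and $\eta\in\mathcal N$ a general point. By generic smoothness, all points of $\mu^{-1}(\eta)$ have the same isotropy algebra $\mathfrak m=(T_\eta\mathcal N)^\perp$. As $\eta$ is general, $\gf_\eta$ acts trivially on $T_\eta\mathcal N/\gf\eta=(\gf_\eta/\mathfrak m)^*$. So $[\gf_\eta,\gf_\eta]\subset\mathfrak m$.

By coisotropy, the $G_\eta^0$-orbits are open in $\mu^{-1}(\eta)$. They are quotients of a commutative linear group, so $\mu^{-1}(\eta)$ is affine.

Resolve the base ideal of the linear system $\gf\to H^0(\zeta)$. The pull-back of $\zeta$ is $\varphi^*\Oc(1)+R$, where $\varphi$ is a morphism to a projective space and $R$ is effective. On a general fiber of $\varphi$, the complement of $R$ is affine. So $R$ is relatively big, and $\zeta$ is big.

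\step{A center without sections.} By the base point free theorem, $\zeta$ is the pull-back of an ample Cartier divisor $A$ under a birational $G$-morphism $\Pbb\to Z$, with $Z$ normal. This morphism is crepant and $-K_Z=nA$.

Suppose that $X$ is not homogeneous. The base locus of $\zeta$ contains the projectivized conormal bundle of a closed $\Aut^0(X)$-orbit, which is smooth of codimension $n$. So the base ideal of $A$ has log canonical threshold $c\leq n$.

Put $\Theta=\frac ck(A_1+\dots+A_k)$, with $k>c$ and $A_i\in|A|$ general. The pair $(Z,\Theta)$ is log canonical. Its centers are those of the base ideal, so they are $G$-stable and lie in the base locus. Let $W$ be a minimal one. The divisor $A-K_Z-\Theta\equiv(n+1-c)A$ is ample. Hence $H^0(W,A)=0$.

\step{A section on $W$.} Every $B^-$-fixed point of $W$ lifts to a $B^-$-stable line in the conormal space of a closed $G$-orbit. These conormal spaces are multiplicity free, so $W$ has finitely many $B^-$-fixed points.

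Embed $W$ by some $lA$, and choose a generic dominant one-parameter subgroup. The sections of maximal weight define the limit map from a dense open subset of $W$ to the set of $B^-$-fixed points. This map is constant, so there is only one such section $s$, up to a scalar.

The affine variety $\{s\neq0\}$ is contracted to a point. On it the units are constant and the linearized bundle $A$ is trivial. Thus $s=t^l$ for a rational section $t$ of $A$. As $W$ is normal, $t$ is regular. This is a contradiction.
\end{proof}

\section{Non-homogeneous varieties}\label{s4}

\begin{prop}\label{exist}
Each row of Table~1 is the diagram of a smooth projective spherical variety with Picard number~1. These 21 varieties are pairwise non-isomorphic. None of them is homogeneous or is isomorphic to a horospherical variety.
\end{prop}

\begin{proof}
Put $M=\ker d$. Let $G$ be the product of $G'$ and the torus with character group $M/(M\cap\mathbb Q\Sigma)$. This torus is trivial except for $X_{17}$. Substituting the weights turns each formula of the table into a root from the list of Section~\ref{s1}, with the prescribed positive part and black nodes. For instance, for $X_{18}$ we get $\alpha_2,\alpha_4,\alpha_1,\alpha_3$. So $M$ embeds in the character lattice, and we have a homogeneous spherical datum. Every such datum comes from a spherical homogeneous space \cite{Lu,BP}.

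The images of the proper subsets of $\Delta$ in the dual of $M$ generate the cones of a complete simplicial fan. Keep those whose relative interior meets the valuation cone, each with its colors. This defines a complete embedding whose $B$-stable prime divisors form $\Delta$ and whose class group is $\Zbb$. Each closed orbit corresponds to a conical set $\Delta\setminus\{D\}$.

Here are all the $D$ for which $\Delta\setminus\{D\}$ is conical. For each other $D$, a sum of at most three roots of $\Sigma_{\Delta\setminus\{D\}}$ is non-negative outside $D$.
\begin{center}\small
\begin{tabular}{lll}
\hline
variety & $D$ & $\Delta\setminus\{D\}$\\ \hline
$X_1;\ X_2,X_3$ & $A$ & $\Cbb^3$; $\Cbb^2$\\
$X_4;\ X_5$ & $A$ & $S^2\Cbb^2$; $\Cbb^2\otimes\Cbb^2$\\
$X_6,\dots,X_9$ & $A_1,A_2$ & $\Cbb^q$ for $\SO_q$, $q=3,4,6,10$\\
$X_{10};\ X_{11};\ X_{12}$ & $A_1,A_2$ & $\Cbb^2\otimes\Cbb^3$; $\Cbb^2\otimes\Cbb^4$; $\Lambda^2\Cbb^5$\\
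$X_{13}$ & $A,K$ & $\Cbb^2\otimes\Cbb^3$\\
$X_{14};\ X_{15};\ X_{16}$ & $A_1,A_2,A_3$ & $\Cbb^4\oplus\Cbb^{4*}$; $\Cbb^2\oplus\Cbb^2$; $\Cbb^3\oplus\Cbb^3$\\
$X_{17}$ & $A$; $K,K'$ & $\mathrm P_1(3)\oplus\Cbb$; $\mathrm P_1(4)$\\
$X_{18}$ & $A_2,A_4$ & $\mathrm P_1(4)$\\
$X_{19},X_{20},X_{21}$ & $A_1,A_2$; $H_3$ & $\mathrm P_3(5)$; (T) or $\Spin_8$\\ \hline
\end{tabular}
\end{center}
In each case $d(D)=1$, so the affine slice has the weight monoid and the spherical roots of the module shown. These data determine an affine spherical variety \cite{Lo2}. So the embedding is smooth along its closed orbits, hence everywhere. Being smooth and complete with Picard group $\Zbb$, it is projective.

The dimension is $r$ plus the number of positive roots of $G'$ not supported on black nodes. By \cite{Br97}, $-K_X=\sum a_KK$. Here $a_K=1$ if $K$ is $G$-stable, split, or the color of a loop $2\alpha$. Otherwise $a_K=2-\langle2\rho_0,\check\alpha\rangle$, where $\alpha$ moves $K$ and $2\rho_0$ is the sum of the positive roots of $G'$ supported on black nodes. This gives the last two columns of Table~1, and the 21 pairs are distinct.

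For Pasquier's non-homogeneous varieties, the dimension and index are
$$\Bigl(\tfrac{m(m+3)}2,\,m+2\Bigr),\quad(9,7),\quad\Bigl(k(2m+1-k)-\tfrac{k(k-1)}2,\,2m+2-k\Bigr),\quad(23,6),\quad(7,4).$$
None of these pairs occurs in Table~1. Among flag varieties with Picard number~1, the only coincidences are between $X_2,X_6,X_8,X_{15}$ and, respectively, $Gr(2,6)$, the adjoint variety of $G_2$, $Gr(2,9)$ and $LG(3,6)$. But $h^0(\Oc(1))$ equals $14,13,31,13$ for the former and $15,14,36,14$ for the latter.
\end{proof}

\begin{prop}\label{ident}
The diagrams of Table~2 belong to the varieties named in its last column.
\end{prop}

\begin{proof}
We first check that each named variety is spherical under a subgroup of type $G'\times\Cbb^*$. For a horospherical variety of rank~1, it suffices that $G'$ be spherical on the flag variety over which the open orbit is a $\Cbb^*$-bundle.
\begin{itemize}
\item For (d) and (e), restriction from $\Spin_{2n+1}$ to $\Spin_{2n}$ is multiplicity free.
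\item For (b), $G_2$ is transitive on the five-dimensional quadric, and its Levi subgroup is spherical on the fiber $\Pbb(\Cbb\oplus\Cbb^2\oplus\Cbb)$ of the flag variety. The flag variety for (c) has the same open orbit $G_2\times^{\SL_3}\Pbb^2$.
\item For (f) and (g), write the ambient space as $V_1\oplus V_2\oplus\Cbb$, where $\Cbb$ is the kernel of the form. Take the point $U\oplus\Cbb$, with $U\subset V_1$ isotropic. The normal space to its orbit is $(U^*\oplus\Cbb)\otimes V_2\oplus(U^\perp\cap V_1)/U$. It is spherical if $\dim U=1$ or $\dim V_2=2$.
\item For (a), the normal space to a closed $G_2\times\Cbb^*$-orbit of $X_2$ is the spherical module $\Cbb^2\oplus\Cbb$.
\item For (h) and (i), the open orbits $\SL_6/\Sp_6=\SL_5/\Sp_4$ and $\SL_3$ are spherical under $\operatorname{GL}_5$ and $\SL_3\times\operatorname{GL}_2$, respectively.
\end{itemize}
These varieties are not homogeneous. By Proposition~\ref{nef}, their diagrams are among those of Theorem~\ref{classif}.

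The $G'$-module $H^0(\Oc(1))$ is the sum of the simple modules of highest weight $\lambda_K$ with $d(K)=1$. Together with $G'$, it distinguishes all rows of both tables from one another and from Pasquier's non-homogeneous horospherical actions. Restricting this module to the subgroup singles out the stated row in each case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $T_X$ is nef, then $X$ is a flag variety by Proposition~\ref{nef}. Otherwise Theorem~\ref{classif} applies. In the horospherical case $X$ is in class (ii) by \cite{Pa07,Pa09}. Since the diagram determines the variety, Propositions~\ref{exist} and~\ref{ident} settle the other cases. Proposition~\ref{exist} also gives the existence of the $X_i$ and the last assertion.
\end{proof}

\section{On two-orbit varieties}\label{s5}

In large dimension, Pasquier's theorem holds with ``spherical'' in place of ``horospherical''.

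\begin{cor}
Let $X$ be a non-homogeneous smooth projective spherical variety with Picard number~1. Then every spherical action on $X$ has rank at most~5. If $\dim X>41$, then $X$ is an odd symplectic grassmannian or the variety $(B_m,\omega_{m-1},\omega_m)$; in particular $\Aut(X)$ is connected, is not reductive, and has two orbits. The variety $X_{21}$ shows that both bounds are optimal.
\end{cor}

\begin{proof}
The bounds are read from Tables~1 and~2. The statement on $\Aut(X)$ is \cite[Th.~4.1]{Pa07}.
\end{proof}

\begin{rem}
The variety $X_3$ has two orbits under $\Spin_7$. It is not homogeneous, so these are also the orbits of $\Aut^0(X_3)$. Its slice is $\Cbb^2$, so the blow-up of the closed orbit again has two orbits. Thus $X_3$ should be added to the list of \cite[Th.~0.2]{Pa09}. That theorem is not used in this paper.
\end{rem}

\end{document}
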